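\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\epsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\sm}{\smallsetminus}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}

\title[Hyperbolicity of the full horseshoe]{Hyperbolicity of the full renormalization horseshoe in every even degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the full renormalization horseshoe of real unicritical maps is uniformly hyperbolic, with one unstable direction, in every even degree $d$. We deduce that the infinitely renormalizable parameters of the real family $x^d+c$ have zero Lebesgue measure, so that almost every unimodal map of this family is regular or stochastic. The expansion comes from the loss of mass of quadratic differentials under push-forward. The only geometric input needed for it is the a priori bounds.
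\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Renormalization Conjecture in higher degree}
Lyubich \cite{L2} proved that renormalization of real quadratic-like maps is hyperbolic, uniformly over all combinatorics. He deduced that almost every real quadratic polynomial is regular or stochastic.

In an arbitrary even degree, Avila and Lyubich \cite{AL} constructed the full renormalization horseshoe $\cA$ and proved that the renormalization operator $R$ contracts its hybrid classes exponentially. Avila, Lyubich and Shen \cite[Theorem 1.1]{ALS} proved that almost every unimodal map $P_c(x)=x^d+c$ is regular, Collet--Eckmann, or infinitely renormalizable. Two statements were left for later work: that $R$ expands transversally to the hybrid classes, and that the third alternative has measure zero. We prove both.

\subsection{Statement of the results}
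Fix an even $d\ge2$. We consider unicritical polynomial-like germs of degree $d$ with connected filled Julia set $K(f)$. A germ is \emph{normalized} if its critical point is $0$ and $f(0)=-1$. This differs from the convention of \cite{AL} by a rescaling. Let $\cI(\delta)$ be the set of real normalized infinitely renormalizable germs with $\operatorname{mod}f\ge\delta$. We write $p_n$ for the total period of $R^nf$, with $p_0=1$.

Given a small $r>0$, let $W_f$ be the disk bounded by the level $r$ of the Green function of $K(f)$. The \emph{tangent space} $T_f$ consists of the bounded holomorphic functions $v=O(z^d)$ on $W_f$, with the sup norm $\|v\|$. The vector $DR^nv$ is the derivative at $t=0$ of the normalized $p_n$-th iterate of $f+tv$. As in \cite{L1}, $v$ is \emph{horizontal} if
\[ v=\alpha\circ f-f'\alpha\quad\text{near }K(f), \]
where $\alpha$ is a quasiconformal (qc) vector field with $\db\alpha=0$ a.e.\ on $K(f)$ and $\alpha(0)=\alpha(-1)=0$. The horizontal vectors form the tangent space $E^s_f\subset T_f$ to the hybrid class, and $DR$ preserves them. Put $|v|_\perp=\operatorname{dist}(v,E^s_f)$.

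\begin{main}
The horseshoe $\cA$ is uniformly hyperbolic. Namely, for every small $r$ there are $C$, $n_0$, $\lambda<1$ and a $DR$-invariant splitting $T_f=E^s_f\oplus E^u_f$, $f\in\cA$, such that $\dim E^u_f=1$, both projections have norm at most $C$, and for $n\ge n_0$
\[ \|DR^nv\|\le C\lambda^n\|v\|\ \text{ on }E^s_f,\qquad \|DR^nv\|\ge C^{-1}\lambda^{-n}\|v\|\ \text{ on }E^u_f. \]
\end{main}

The new estimates behind it hold off the horseshoe as well.

\begin{thm}\label{trans}
For every $\delta>0$ and every small $r$ there are $C$, $n_0$, $\lambda<1$ such that for $f\in\cI(\delta)$, $v\in T_f$ and $n\ge n_0$,
\begin{align}
|DR^nv|_\perp&\ge C^{-1}\lambda^{-n}|v|_\perp,\label{exp}\\
\|DR^nv\|&\le C\big(|DR^nv|_\perp+\|v\|\big).\label{cone}
\end{align}
\end{thm}

\begin{thm}\label{zero}
Let $d\ge4$, and let $P_c$ be real and infinitely renormalizable. Then there are intervals centered at $c$, with lengths tending to $0$, in which the regular parameters fill a proportion bounded away from $0$. Hence the real infinitely renormalizable parameters have zero Lebesgue measure.
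\end{thm}

Together with \cite[Theorem 1.1]{ALS}, this gives:

\begin{cor}\label{ros}
Let $d\ge4$. For almost every real $c$ such that $K(P_c)$ is connected, $P_c$ either has an attracting cycle or is Collet--Eckmann. In the latter case it has an absolutely continuous invariant probability measure.
\end{cor}

\begin{rem}
For $d=2$ the hyperbolicity and the measure statement are due to Lyubich \cite{L2}; our argument gives a new proof of the former. For $d\ge4$ they were announced as forthcoming in \cite{AL,ALS}, and we know of no proof in the literature. Clark \cite{Cl} states the dichotomy for analytic families, in a paper devoted to the lamination by hybrid classes. As far as we know, the infinitely renormalizable case there rests on the announced result.
\end{rem}

\subsection{Outline of the proof}\

\smallskip\emph{Covectors.} If $\Phi$ is a quadratic differential and $\Phi-f_*\Phi$ is holomorphic, then the functional $v\mapsto\oint\Phi\,v/f'$ kills $E^s_f$ (\S\ref{s2}). The same $\Phi$ represents this functional on every level of renormalization. So expansion amounts to exponential decay of the size $N_n$ of $\Phi$ on level $n$.

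\smallskip\emph{Loss of mass.} Push-forward destroys mass by cancellation. We show that the mass destroyed on level $n$ bounds $N_n$, up to a small error (\S\ref{s3}). The main step is a Harnack-type inequality, which prevents the mass from concentrating near the boundary of the renormalization domain. On the other hand, all the mass destroyed on the levels $m>n$ has entered through level $n$. Thus $\sum_{m>n}N_m\le CN_n$, which is exponential decay (\S\ref{s4}).

\smallskip\emph{Angles.} Sources with poles on the critical orbit control, by duality, the speed at which that orbit moves. This gives \eqref{cone}.

\smallskip\emph{Parameter disks.} The last estimate survives a complex perturbation of the renormalization, even one that disconnects its Julia set. Integrating it, we obtain transverse parameter disks of definite size. Koebe's theorem then yields Theorem \ref{zero} (\S\ref{s5}).

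\subsection{Comparison with earlier approaches}
For bounded combinatorics, contraction comes from \cite{Su,McM2}, and expansion was derived from rigidity by the Small Orbits Theorem \cite{L1}. Smania \cite{Sm} proved hyperbolicity for multimodal maps of bounded type, by solving a cohomological equation in the spirit of \cite{ALM}. He singled out the transverse direction as the main difficulty for unbounded type. The treatment of unbounded type in \cite{L2} uses parabolic towers and the growth of moduli in the principal nest, and the latter is special to degree two. Wang \cite{W} extended the horseshoe of \cite{AL} to multimodal maps. Lin, Shen and Wang \cite{LSW} recently proved in great generality that hybrid classes are locally submanifolds of the expected codimension.

Several of our tools are borrowed. Contraction of quadratic differentials under push-forward is Thurston's principle \cite{DH}. Epstein \cite{Ep}, Tsujii \cite{Ts}, Levin \cite{Le} and Makienko \cite{Ma} applied it to infinitesimal rigidity and transversality. The series $\sum f^k_*\varphi$ and its Abel summation come from that line of work. Obtaining a definite loss of mass from a geometric limit is an idea of McMullen \cite{McM1}. The horizontal--vertical decomposition and the strategy of looking for gaps in parameter space are Lyubich's \cite{L1,L2}. What we add is Theorem \ref{loss}, its summation over the levels, and its stability under perturbation.

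\subsection{Basic notation}
For a quadratic differential $q$ and a vector field $\alpha$ we write $\psi^*q=(q\circ\psi)\psi'^2$ and $\psi^*\alpha=(\alpha\circ\psi)/\psi'$. Summing over the inverse branches of $f$, we set $f_*q=\sum\psi^*q$ and $f_*|q|=\sum|\psi^*q|$. The mass of $q$ on $E$ is $\|q\|_E=\int_E|q|$, while $|v|_E$ is a sup norm. The sign $\oint$ includes the factor $dz/2\pi i$. The $a$-neighborhood of a set $X$ is $X^a$. The \emph{polar part} $F_-$ of a function holomorphic on an annulus is the summand of its Cauchy decomposition that extends outwards and vanishes at $\infty$. Finally, $c_k=f^k(0)$.

\section{Models, horizontal vectors, and covectors}\label{s2}

\subsection{Background}
We use the following results.

\smallskip\noindent(F1) The set $\cF=\bigcup_{n\ge0}R^n\cI(\delta)$ is precompact, and the little Julia sets of level $n$ are uniformly exponentially small in $n$. If the range of a pre-renormalization lies in the range of a representative of $f$, then it is an iterate of that representative. See \cite[Theorem 6.1, Lemmas 2.9, 2.10]{AL}; the bounds are due to \cite{Su,LvS,LY}.

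\smallskip\noindent(F2) The external map and the straightening $\chi$ give a homeomorphism from the space of germs onto the product of the space of expanding circle maps and the Multibrot set. It commutes with complex conjugation, and the fibers of $\chi$ are the hybrid leaves. For two maps in one leaf, a qc map between the complements of their domains that is equivariant on the boundary and close to the identity extends to a hybrid conjugacy with the same dilatation. See \cite[Theorem 2.2, Lemma 2.5]{AL}.

\smallskip\noindent(F3) If $\tilde f$ lies in the hybrid leaf of $f\in\cF$ and has definite modulus, then $R^n\tilde f-R^nf$ is uniformly exponentially small on a definite neighborhood of $0$. The horseshoe lies in some $\cI(\delta)$, and $R$ is a bijection of it. See \cite[Theorems 4.3, 5.1, 6.2, 9.2]{AL}.

\smallskip\noindent(F4) Hyperbolic parameters are dense in the real family $P_c$ \cite{KSS}. The Julia set of a real $P_c$ carries no invariant line field; see \cite{CST} and the references there.

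\subsection{Models}\label{models}
A \emph{model} is a real normalized polynomial-like map $g:V_0\to V_{-1}$, between smooth real-symmetric disks, whose germ lies in $\overline\cF$. We put
\[ V_j=g^{-j}(V_0),\qquad x=g(-1)>0,\qquad X=[-1,x]. \]
Then $g(X)=X$. Let $\beta\ge x$ be the fixed endpoint of the interval $K(g)\cap\R$. The \emph{Ulam--Neumann} maps are those with $x=\beta$.

Models are always taken from a \emph{compact family}: along a subsequence of any sequence, the boundary curves converge smoothly and the maps converge near $\overline V_0$. One gets such a family by cutting fundamental annuli along their core geodesics. It stays compact when $V_0$ is replaced by a fixed $V_m$. Constants may depend on the family. A bound ``on compact subsets'' of a domain may also depend on the distance to its boundary.

A level $n\ge1$ of $f\in\cF$ is \emph{$\kappa$-good} if $p_n\ne2p_{n-1}$, or if $\beta-x\ge\kappa$ for $R^nf$. Maps renormalizable with period two stay away from the Ulam--Neumann maps. So there is $\kappa_0>0$ such that one of any two consecutive levels is $\kappa_0$-good. We call such levels \emph{good}.

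\begin{lem}\label{unbr}
Fix $\kappa>0$ and a compact family of representatives of the germs $f\in\cF$. There are $\rho>0$ and a compact family of models with the following property. On every $\kappa$-good level, after rescaling, $f^{p_n}$ restricts to one of these models, and $f^k(X^{2\rho})\cap V_{-1}=\emptyset$ for $0<k<p_n$.
\end{lem}

This form of the unbranched a priori bounds is proved in Appendix \ref{app}.

We make our choices in the following order. First we fix the models of the good levels. Next we take $r$ so small that $W_g\subset V_3$ for these models, and that each $W_f$, $f\in\cF$, is well inside the domain of a representative. Then we choose for each $f\in\cF$ a \emph{small model}, with $V_0$ well inside $W_f$. By (F1), the models of the good levels $n\ge n_0$ are iterates of the small model $f:V_3\to V_2$.

\subsection{Covectors}
Let $g$ be a model and $K=K(g)$. Let $h$ be an integrable quadratic differential on $V_2$, holomorphic except for at most simple poles at $0,-1,x$. The preimages of a fundamental annulus are disjoint, so $\Phi_h=\sum_{k\ge0}g^k_*h$ converges on $V_2\sm K$, and
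\begin{equation}\label{flux}
\|\Phi_h\|_{V_m\sm V_{m+1}}\le\|h\|_{V_2},\qquad m\ge2 .
\end{equation}
Integrating over a curve that closely surrounds $K$, define
\[ \Lambda_h(v)=\oint\Phi_h\,\frac v{g'}+v(-1)\Res_xh . \]
Apart from the use of $\Lambda_h$, the next lemma is essentially known \cite{L1,LSW}.

\begin{lem}\label{hor}
\emph{(a)} $\Lambda_h$ vanishes on horizontal vectors, and $|\Lambda_h(v)|\le C\|h\|_{V_2}|v|_\perp$.

\emph{(b)} Let $g$ be a small model. Every $v\in T_g$ is a sum $v^h+v^\perp$, with
\[ v^h=\alpha\circ g-g'\alpha\ \text{ on }V_1,\qquad v^\perp=\zeta\circ g-g'\zeta\ \text{ off }K . \]
Here $\alpha$ is a qc field on $\C$ that makes $v^h$ horizontal, $\|\db\alpha\|_\infty\le C\|v\|$, and $\zeta$ is holomorphic on $\C\sm K$. Moreover
\[ \|v^\perp\|\le C\sup\{|\Lambda_\varphi(v)|:\ \varphi\text{ holomorphic},\ \|\varphi\|_{V_2}\le1\}. \]

\emph{(c)} Suppose the critical orbit is finite, and its velocities $\dot c_k$ in the direction $v$ satisfy $\dot c_k=\dot c_l$ whenever $c_k=c_l$. Then $v$ is horizontal.

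\emph{(d)} For $g\in\cF$, the space $E^s_g$ is a closed hyperplane.
\end{lem}

\begin{proof}
Put $u=v/g'$. Suppose that $u=g^*\alpha-\alpha$ on $\overline V_{m+1}\sm K$, where $m\ge3$ and $\db\alpha$ is bounded. Then $\db\alpha$ is $g$-invariant. Since $g_*\Phi_h=\Phi_h-h$, Stokes' formula gives
\begin{equation}\label{stokes}
\oint\Phi_hu=\frac1\pi\int_{V_m\sm V_{m+1}}\!\!\Phi_h\,\db\alpha-\oint_{\partial V_m}\!\!h\alpha
=\frac1\pi\int_{V_m\sm K}\!\!h\,\db\alpha-\oint_{\partial V_m}\!\!h\alpha .
\end{equation}

(a) For horizontal $v$, the right side equals $-\alpha(x)\Res_xh$, and $\alpha(x)=v(-1)$. The bound follows from \eqref{flux}.

(b) Take a smooth field $\alpha_0$ on $\C\sm V_1$, equal to $-u$ near $\partial V_1$, and to $0$ near $\partial V_0$ and beyond. Extend it to $\C\sm K$ by $\alpha_0=g^*\alpha_0-u$. Then $\|\db\alpha_0\|_\infty\le C\|v\|$. Let $\alpha=O(z)$ be the qc field that vanishes at $0,-1$ and has $\db\alpha=\db\alpha_0$ off $K$, $\db\alpha=0$ on $K$. Then $\zeta=\alpha_0-\alpha$ is the sum of $\zeta_-$ and an affine field, and we obtain the decomposition.

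By \eqref{stokes}, $\Lambda_\varphi(v)=-\oint\varphi\zeta$. Taking $\varphi=1/(z-y)$, we bound $\zeta_-$ outside $V_0$ by the supremum in the statement. This bounds $\zeta_-\circ g-g'\zeta_-$ on $\partial W_g$, hence on $W_g$. An affine field $A+Bz$ contributes $A-B-Ag'+O(z^d)$ to $v^\perp$. Since $v^\perp=O(z^d)$, the coefficients $A,B$ are bounded too.

By (a) and (b), $E^s_g$ is the common kernel of the $\Lambda_\varphi$, and $v^\perp=0$ on it.

(c) Subtract the horizontal vector given by a polynomial field with values $\dot c_k$ at $c_k$. Now $u$ vanishes on the critical orbit. The partial sums of $\Phi_\varphi$ have at most simple poles, all on this finite set. By the maximum principle the same holds for $\Phi_\varphi$. Hence $\Lambda_\varphi(v)=0$ for all $\varphi$.

(d) The operator $\zeta\mapsto(g^*\zeta)_-$ is compact on the space of bounded holomorphic functions outside $V_1$ that vanish at $\infty$. By the Fredholm alternative, $(g^*\zeta)_--\zeta$ is a multiple of $(1/g')_-$ for some $\zeta\ne0$. This equation extends $\zeta$ to $\C\sm K$. After adding an affine field to $\zeta$, we get $v=\zeta\circ g-g'\zeta\in T_g$. Since $\Lambda_\varphi(v)=-\oint\varphi\zeta\neq0$ for some $\varphi$, the codimension is positive.

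By (F4), $\chi(g)$ lies on the boundary of the Multibrot set. So by (F2), $g$ is a limit of maps $g_j$ with periodic critical point. After shrinking the domains, the proofs of (b) and (c) apply to the $g_j$ with uniform constants. Given a plane in $T_g$, part (c) provides unit vectors $v_j$ in it that are horizontal for $g_j$. Their fields have bounded $\db\alpha_j$ by (b). In the limit we get a unit vector $\alpha\circ g-g'\alpha$ in this plane, with $\db\alpha$ invariant. Since $K$ has empty interior, (F4) shows that this vector is horizontal.
\end{proof}

\section{Loss of mass}\label{s3}

\subsection{Returns}
In this section $f$ is a unicritical polynomial-like map with range $\Omega$, or a unicritical polynomial with $\Omega=\C$. Its critical point is $0$, but it is not normalized. Fix a compact family of models and a small $\rho$, with $X^{2\rho}\subset V_4$.

We say that $f$ has a \emph{return} of period $p\ge2$, modeled on $g$, if $V_0\subset\Omega$, the map $G=f^p$ has degree $d$ on the component $U\ni0$ of $f^{-p}(V_0)$, $G(0)=-1$, and
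\begin{equation}\label{sep}
f^k(X^\rho)\cap V_0=\emptyset,\qquad0<k<p.
\end{equation}
We consider two kinds of returns:
\begin{itemize}
\item \emph{exact}: $U=V_1$ and $G=g$;
\item \emph{$\eps$-approximate}: $d\ge4$, $f$ is a polynomial, $g$ is a function of $z^d$, and $|f^p-g|<\eps$ on $V_0$.
\end{itemize}
Approximate returns are needed only for Theorem \ref{zero}. The number $\eps$ is always small. No constant in this section depends on $f$ or $p$.

The \emph{central branches} $\psi_k:V_0\to f^k(U)$, $1\le k\le p$, are the inverses of $f^{p-k}$. By \eqref{sep}, the sets $\psi_k(X^\rho)$ are pairwise disjoint. Put
\[ S=\bigcup_{0\le k<p}f^k(X),\qquad Z=S\cup f(S)=S\cup G(X). \]
We fix $a\ll b\ll\rho$, where $b$ is determined in Lemma \ref{tree}, and $G(X^a)\subset X^b$, $G(X)\subset X^{a/4}$. We also fix a round disk $D\Subset X^b\sm\overline{X^a}$, the same for all models.

Let $\cQ(S)$ be the Banach space of integrable holomorphic quadratic differentials on $\Omega\sm S$. Given $\Phi\in\cQ(S)$ and $s\in[0,1)$, define
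\[ \sigma=\Phi-sf_*\Phi\ \text{ on }\Omega,\qquad h=\Phi-s^pG_*\Phi,\quad h_0=\Phi-s^pg_*\Phi\ \text{ on }V_0, \]
\[ N=\|h_0\|_{V_2},\qquad Y=\|\sigma\|_{\Omega\sm X^a},\qquad\Delta=\int_D\big(G_*|\Phi|+|h|-|\Phi|\big). \]
Thus $N$ measures the mass that enters the renormalization domain, and $\Delta\ge0$ the mass that is lost over $D$. Let $\nu$ be the distance in $L^1(X^b)$ from $h_0$ to the holomorphic differentials.

\begin{thm}\label{loss}
For returns of either kind, $N\le C(\Delta+Y+\nu)$. If the return is exact and $\sigma$ is holomorphic on $\Omega$, then
\[ N\le C\Delta+\tfrac12\|\sigma\|_\Omega . \]
\end{thm}

The proof needs three lemmas.

\subsection{Sums over inverse branches}
The first lemma uses the familiar device of applying the maximal theorem to a subharmonic power of $|q|$; compare \cite{FS}.

\begin{lem}\label{max}
Let $B$ be a simply connected domain, and let $D',D''\Subset B$ be round disks, with $D''$ centered at $z$. Let $\psi_i:B\to\C$ be univalent maps such that the sets $\psi_i(D')$ are disjoint. If $q\in L^1(E)$ is holomorphic on each $\psi_i(D'')\subset E$, then
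\[ \sum_i|\psi_i^*q(z)|\le C(B,D',D'')\,\|q\|_E . \]
\end{lem}

\begin{proof}
Let $M$ be the Hardy--Littlewood maximal function of $|q|^{1/2}1_E$, and let $t_i=|\psi_i'(z)|$. By Koebe's theorem, $\psi_i(D'')$ contains the disk of radius $t_i/C$ about $\psi_i(z)$. Also, $\psi_i(D')$ lies within $Ct_i$ of that point and has area at least $t_i^2/C$. Since $|q|^{1/2}$ is subharmonic, $|q(\psi_iz)|^{1/2}\le CM$ on $\psi_i(D')$. Hence $|\psi_i^*q(z)|\le C\int_{\psi_i(D')}M^2$. Sum over $i$ and use $\int M^2\le C\|q\|_E$.
\end{proof}

We now build a tree of inverse branches defined on $V_1$. A node of \emph{length} $m$ is a branch of $f^{-m}$, and the root is the identity. A node $\psi$ of positive length is \emph{terminal} if $\psi(V_1)$ meets $X^b$. Terminal nodes and the central branch $\psi_1$ have no children. The children of any other node $\psi$ are the $d$ branches of $f^{-1}\circ\psi$.

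\begin{lem}\label{tree}
For suitable $b$ the tree is well defined, and:
\begin{enumerate}
\item the sets $\psi(D)$, over the nodes of positive length, are disjoint;
\item if $\psi$ is neither central nor terminal, then $\psi(V_1)$ avoids $Z\cup X^b$;
\item if $\psi$ is terminal, then $\psi(V_1)\subset X^\rho\sm X^a$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $m_E$ for the hyperbolic metric of $\Omega\sm E$. Let $Z'=S$ in the exact case. In the approximate case let $Z'=S\cup\{y\}$, where $y=-e^{2\pi i/d}\in V_0\sm\R$. In both cases $Z'\subset f^{-1}(Z)$. We claim that
\begin{equation}\label{metric}
m_Z\le m_{Z'}\quad\text{outside }X^b .
\end{equation}
In the exact case $Z=Z'$. Otherwise, consider any sequence of returns with $\eps\to0$. Along a subsequence, $Z$ and $Z'$ converge in the Hausdorff topology of the sphere to sets $S_\infty$ and $S_\infty\cup\{y\}$, where $S_\infty\cap V_0=X$. The hyperbolic metrics converge as well, and in the limit the inequality is strict on $\partial X^b$. So \eqref{metric} holds on $\partial X^b$ for small $\eps$. To propagate it, replace $m_{Z'}$ by the metric $m$ of a large relatively compact subdomain of $\C\sm Z'$. Outside $X^b$, the function $\log(m_Z/m)$ tends to $-\infty$ at the boundary of that subdomain. Its Laplacian is $m_Z^2-m^2$, so it has no positive maximum. Exhausting $\C\sm Z'$ proves \eqref{metric}.

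By \eqref{sep}, a branch $\psi$ of length $0<m<p$ is univalent on $V_0$, and $\psi(V_0)$ avoids $X^\rho$. If $\psi(V_0)$ meets $f^i(X)$, $0\le i\le p$, then \eqref{sep} forces $m+i=p$, so $\psi=\psi_i$. Thus the non-central branches of length less than $p$ map $V_0$ into $\Omega\sm Z$.

We prove by induction that each non-central, non-terminal node maps $V_1$ into $\Omega\sm Z$ and does not expand from the hyperbolic metric of $V_0$ to $m_Z$. Since $Z$ contains the critical value, a child $\psi$ of such a node is univalent. It maps into $\Omega\sm Z'$ and does not expand to $m_{Z'}$. If $\psi$ is not terminal, it avoids $Z$, and \eqref{metric} completes the induction step. If $\psi$ is terminal, then $\psi(V_1)$ has bounded hyperbolic diameter in $\C\sm X$ and meets $X^b$. So it lies in $X^{Cb}$, and we choose $b$ with $Cb<\rho$.

A terminal node of length $p$ avoids $U\supset X^a$. If a longer one met $X^a$, its ancestor $f^p\circ\psi$ would meet $X^b$, which is impossible. This proves (2) and (3).

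Distinct nodes of equal length have disjoint images. Suppose $\psi(D)$ meets $\tilde\psi(D)$, with lengths $0<m<\tilde m$. Then the ancestor $f^m\circ\tilde\psi$ meets $D$, so it is terminal. This contradiction proves (1).
\end{proof}

The point of the next lemma is that a norm on $V_2$ controls $h$ on the larger domain $V_1$.

\begin{lem}\label{harnack}
\emph{(a)} $|\Phi|\le CN$ on compact subsets of $V_2\sm X$.

\emph{(b)} On $V_1$ we have $h=\sigma+h^c+h^n$, where $h^c=\sum_{k<p}s^{p-k}\psi_k^*\sigma$ and $h^n$ is holomorphic. On compact subsets of $V_1$ we have $|h^n|\le C(N+Y)$. On such sets, $|h^c|\le CY$ outside $X^{a/3}$, and everywhere if $\sigma$ is holomorphic.
\end{lem}

\begin{proof}
(a) On $V_2$ we have $\Phi=\sum s^{pk}g^k_*h_0$. Let $B$ be $V_2\sm(-\infty,x]$ or $V_2\sm[-1,\infty)$. All inverse branches of the iterates of $g$ are defined on $B$ and avoid $X$. Apply Lemma \ref{max} to them, with $D'\Subset V_2\sm(\overline V_3\cup\R)$.

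(b) Expand $\Phi$ along the tree. At a node with children, use $\psi^*\Phi=\psi^*\sigma+s\sum\tilde\psi^*\Phi$, where $\tilde\psi$ runs over the children. At $\psi_1$, use $\psi_1^*\Phi=\psi_1^*\sigma+sG_*\Phi$. The remainder after $m$ steps has mass at most $s^m\|\Phi\|_\Omega$. Writing $|\psi|$ for the length, we obtain
\[ h^n=\sum_{\psi\text{ as in (2)}}s^{|\psi|}\psi^*\sigma+\sum_{\psi\text{ terminal}}s^{|\psi|}\psi^*\Phi . \]
The differential $\sigma$ is holomorphic off $Z$. So Lemmas \ref{max} and \ref{tree} bound the two sums by $CY$ and by $C\|\Phi\|_{X^\rho\sm X^a}\le CN$. Lemma \ref{max} bounds $h^c$ in the same way, since $\psi_k(V_0)\cap Z=\psi_k(G(X))$ for $k<p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{loss}]
The differential $h_0$ is holomorphic on $V_0\sm X$. Let $k$ be holomorphic on $X^b$, with $\|h_0-k\|_{X^b}\le2\nu$. Cauchy integrals show that the polar part of $h_0-k$ is $O(\nu)$ outside $X^{b/2}$, and its holomorphic part is $O(\nu)$ inside. Hence $(h_0)_-$ has mass $O(\nu)$ on $V_2$. The maximum principle, applied to $h_0-(h_0)_-$, gives
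\begin{equation}\label{bdry}
N\le C\big(\nu+|h_0|_{\partial V_2}\big).
\end{equation}

Suppose one of the assertions fails. Then there is a sequence of examples with $N=1$, $\Delta\to0$, $\nu\to0$, $\eps\to0$, in which either $Y\to0$, or $\sigma$ is holomorphic and $\|\sigma\|_\Omega\le2$. Pass to a subsequence along which the models converge to some $g$, and $s^p\to\theta\in[0,1]$. By Lemma \ref{harnack} we may assume that $\Phi\to\Phi_\infty$ on $V_2\sm X$. We may also assume that $h\to h_\infty$ on $V_1\sm\overline{X^a}$, where $h_\infty$ is holomorphic on all of $V_1$. By part (a) of that lemma, $h_0-h\to0$ on compact subsets of $V_1\sm X$. So \eqref{bdry} gives $h_\infty\not\equiv0$.

Let $\Phi_1,\dots,\Phi_d$ be the pull-backs of $\Phi_\infty$ by the branches of $g^{-1}$ on $D$. On $D$ we have
\[ \Phi_\infty=\theta\sum\Phi_i+h_\infty,\qquad|\Phi_\infty|=\sum|\Phi_i|+|h_\infty| . \]
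In particular $\Phi_\infty\not\equiv0$. Since $V_2\sm X$ is connected, no $\Phi_i$ vanishes identically. Equality in the triangle inequality shows that the meromorphic functions $\Phi_i/h_\infty$ and $\Phi_\infty/h_\infty$ are positive, hence constant. By analytic continuation, $g^*h_\infty$ is a positive multiple of $h_\infty$ near $K(g)$.

Let $z_0$ be the number of zeros of $h_\infty$ in $K(g)$. Then $g^*h_\infty$ has $dz_0+2(d-1)>z_0$ zeros there, a contradiction.
\end{proof}

\subsection{The mass balance}
The density of the loss under one iterate is
\[ e=f_*|\Phi|+|\sigma|-|\Phi|\ge0 . \]
Put $q=sf_*\Phi$. We have $e\le(f_*|\Phi|-|q|)+2|\sigma|$, and the bracket is non-negative. Hence
\begin{equation}\label{total}
\int_\Omega e\le\|\sigma\|_\Omega,\qquad\int_{\Omega\sm X^a}e\le\|\Phi\|_\Omega-\|q\|_\Omega+2Y .
\end{equation}
Let $F_0=G_*\Phi$, and for $1\le k\le p$ let $F_k=\psi_k^*\Phi$ and $r_k=F_k-sF_{k-1}$. Thus $r_k$ is the sum of $\psi_k^*\sigma$ and the contributions of the non-central children of $\psi_k$, and $h=\sum s^{p-k}r_k$. We have
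\[ \psi_1^*e=G_*|\Phi|+|r_1|-|F_1|,\qquad\psi_k^*e\ge|F_{k-1}|+|r_k|-|F_k|\quad(k\ge2). \]
Adding these relations gives
\begin{equation}\label{local}
\Delta\le\sum_{k=1}^p\int_{\psi_k(D)}e .
\end{equation}

In the approximate case, $G$ and $g$ are both functions of $z^d$. So $H=g\circ G^{-1}$ is well defined on $V_0$. It is $\eps$-close to the identity, hence univalent on $V_1$, and it maps $G(X)$ onto $X$. In the exact case put $H=\mathrm{id}$.

\begin{prop}\label{green}
For every $\varphi\in\cQ(S)$ and $s\in[0,1)$ there is $\Phi\in\cQ(S)$ such that:
\begin{enumerate}
\item $N\le C\|\varphi\|_\Omega$;
\item $\sigma-\varphi$ is holomorphic off $X\cup G(X)$, and is zero in the exact case;
\item near $X$, $h_0-\varphi-H_*h^c$ is holomorphic except for at most simple poles at $0,-1$.
\end{enumerate}
\end{prop}

\begin{proof}
In the exact case take $\Phi=\sum s^kf^k_*\varphi$. Then $\Delta\le\|\varphi\|_\Omega$ by \eqref{total} and \eqref{local}. Also $Y,\nu\le\|\varphi\|_\Omega$, because the sets $\psi_k(X^b)$ are disjoint. So Theorem \ref{loss} applies.

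In the approximate case, $f_*$ creates singularities on $G(X)$, and we move them back to $X$. For $q\in\cQ(f(S))$ let
\[ \xi(q)=(H_*q-q)_--\frac Az-\frac B{z+1}, \]
where $A,B$ are chosen so that $\xi(q)=O(z^{-3})$ at infinity. Let $M$ be the supremum of $|q|$ on $X^b\sm X^{a/2}$. By Cauchy's formula, $A$, $B$ and $\|\xi(q)\|_{\C\sm X^a}$ are $O(\eps M)$. On $X^a$, the sum $q+\xi(q)$ differs from $H_*q$ by the two poles and a holomorphic term of size $O(\eps M)$. Since $H_*$ preserves mass,
\begin{equation}\label{move}
q+\xi(q)\in\cQ(S),\qquad\|q+\xi(q)\|_\C\le\|q\|_\C+C\eps M .
\end{equation}
So $T=(\mathrm{id}+\xi)f_*$ is a bounded operator on $\cQ(S)$.

Suppose that $\Phi-sT\Phi=\varphi$, and put $q=sf_*\Phi$. Then $\sigma=\varphi+\xi(q)$, which gives (2) and $Y\le\|\varphi\|_\C+C\eps M$. On $V_1$ we have
\[ q=s^pG_*\Phi+h^c+h^n,\qquad H_*G_*\Phi=g_*\Phi . \]
This gives (3) and $\nu\le\|\varphi\|_\C+Y+C\eps M$. By Lemma \ref{harnack} it also gives $M\le C(N+Y)$. By \eqref{total}, \eqref{local} and \eqref{move}, $\Delta\le\|\varphi\|_\C+C\eps M+2Y$. Theorem \ref{loss} now yields
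\[ N+M\le C\big(\|\varphi\|_\C+\eps M\big). \]
For small $\eps$ we conclude that $N+M\le C\|\varphi\|_\C$. Then \eqref{move} gives $(1-s)\|\Phi\|_\C\le C\|\varphi\|_\C$.

So the operators $\mathrm{id}-sT$ are bounded below, locally uniformly in $s\in[0,1)$. By the method of continuity they are invertible, and the required $\Phi$ exists.
\end{proof}

\section{From loss of mass to hyperbolicity}\label{s4}

\subsection{Passing between levels}
We consider returns in two situations.
\begin{itemize}
\item[(A)] The return is exact. Up to rescaling, $f$ is a small model restricted to $V_3\to V_2$, and it is deformed in the direction $v\in T_f$.
\item[(B)] The return is approximate, and $f$ is deformed through unicritical polynomials.
\end{itemize}
A dot denotes the derivative along the deformation $f_t$. We rescale $f_t$ so that $f_t^p(0)=-1$, and put $w=\dot G$. Thus $\dot c_0=\dot c_p=0$ and $\dot c_{2p}=w(-1)$.

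Let $\varphi$ be a rational differential, integrable on $\C$, with poles in $\{c_0,\dots,c_{2p-1},x\}$. In case (A) we also allow any integrable holomorphic $\varphi$ on $\Omega$. Put
\[ \langle\varphi\rangle=\sum_{k<2p}\dot c_k\Res_{c_k}\varphi+\dot c_{2p}\Res_x\varphi . \]
In case (A) let $\Gamma$ be a curve around $K(f)$, and let $I=\oint_\Gamma(\sum_kf^k_*\varphi)\,v/f'$. As in \eqref{flux}, $|I|\le C\|\varphi\|_\Omega\|v\|$. In case (B) let $I=0$.

\begin{lem}\label{transfer}
Let $h_1$ be a limit, as $s\to1$, of the differentials $h_0$ given by Proposition \ref{green}. Then $h_1$ has at most simple poles at $0,-1,x$, and
\[ \langle\varphi\rangle=\Lambda_{h_1}(w)-I+O\big(\eps\|\varphi\|_\Omega|w|_{V_2}\big). \]
The error term is absent in case \emph{(A)}. In particular, $\Lambda_\varphi(v)=\Lambda_{h_1}(w)$ for holomorphic $\varphi$.
\end{lem}

\begin{proof}
For $k<p$, the poles of $\psi_k^*\varphi$ are at $-1$ and $c_{2p}$, and $H$ sends these points to $-1$ and $x$. So Proposition \ref{green} shows that the $h_0$ have the stated poles and bounded mass on $V_2$. Hence limits $h_1$ exist.

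Let $u=\dot f/f'$. We claim that $\oint_\Gamma\Phi u\to I$ as $s\to1$. In case (B), take for $\Gamma$ a large circle; the integral is zero because $\Phi u=O(z^{-2})$. In case (A), the rescaling adds to $v/f'$ a multiple of $f^*z-z$. This contributes a multiple of $\oint_\Gamma((1-s)f_*\Phi-\varphi)z$, which tends to $0$ because $\oint_\Gamma\varphi z=0$.

Deform $\Gamma$ into curves around the components of $S$. With $\gamma=\partial V_3$,
\[ \oint_\Gamma\Phi u=\oint_{G^{-1}\gamma}\Phi u+\sum_{k<p}\oint_\gamma\psi_k^*\Phi\;\psi_k^*u . \]
For $k<p$, the field $\psi_k^*u$ is holomorphic on $V_0$. By the recursion for $F_k$, so is the differential $\psi_k^*\Phi-s^kG_*\Phi-\sum_{i\le k}s^{k-i}\psi_i^*\varphi$. The chain rule gives
\[ \sum_{k=0}^{p-1}(f^k)^*u=\frac w{G'},\qquad\sum_{k=i}^{p-1}\psi_k^*u=-\frac{\dot\psi_i}{\psi_i'} . \]
Since $\Phi$ is bounded on $G^{-1}\gamma$ uniformly in $s$, we get
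\[ I=\oint_{G^{-1}\gamma}\Phi\,\frac w{G'}-\sum_{i<p}\oint_\gamma\psi_i^*\varphi\,\frac{\dot\psi_i}{\psi_i'}+o(1). \]
Differentiate $c_i=\psi_i(-1)$ and $c_{p+i}=\psi_i(c_{2p})$. This shows that the last sum equals $\langle\varphi\rangle-\vartheta w(-1)$, where
\[ \vartheta=\Res_x\varphi+\sum_{i<p}\Res_{c_{2p}}\psi_i^*\varphi . \]
The absolute values of these residues add up to $O(\|\varphi\|_\Omega)$, because the sets $\psi_i(X^\rho)$ are disjoint. So $\vartheta=\Res_xh_1+O(\eps\|\varphi\|_\Omega)$ by Proposition \ref{green}(3). Replacing $G'$ by $g'$ in the integral costs $O(\eps N|w|_{V_2})$. Finally, $\Phi=\sum s^{pk}g^k_*h_0$ converges to $\Phi_{h_1}$ on $V_3\sm K(g)$.
\end{proof}

\subsection{Expansion}

\begin{proof}[Proof of \eqref{exp} on good levels]
Fix a large $L$, and let $n\ge L$ be good. Choose $0=m_0<m_1<\dots<m_J=n$, with gaps between $L$ and $3L$, such that $m_1,\dots,m_J$ are good. Let $g_0$ be the small model of $f$. For $j\ge1$, let $g_j$ be the model of level $m_j$, viewed in the plane of $f$.

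Let $\varphi$ be holomorphic on $\Omega$, and let $\Phi=\sum s^kf^k_*\varphi$. Denote by $h^{(j)},N_j,\Delta_j$ the objects of \S\ref{s3} on level $m_j$. Put $h^{(0)}=\varphi$ and $N_0=\|\varphi\|_\Omega$. Every $h^{(j)}$ is holomorphic, by Lemma \ref{harnack}(b).

For $j>i$, we may regard $g_j$ as an exact return of $g_i:V_3\to V_2$. Then $s$ is replaced by $s^{p_{m_i}}$ and $\sigma$ by $h^{(i)}$, while $N_j$ and $\Delta_j$ do not change. Theorem \ref{loss} gives
\[ N_j\le C\Delta_j+\tfrac12N_{j-1}. \]
Let $i<j<j'$. By (F1) and Koebe's theorem, for large $L$ each set $\psi_{k'}(D)$ of the return $g_{j'}$ lies in a set $\psi_k(X^a)$ of the return $g_j$. So the sets $\psi_k(D)$, over all $k$ and all $j>i$, are disjoint. Therefore \eqref{total} and \eqref{local} give
\[ \sum_{j>i}\Delta_j\le N_i . \]
Together the two inequalities yield $\sum_{j>i}N_j\le(2C+1)N_i$. So the tails $\sum_{j\ge i}N_j$ decrease geometrically, and $N_J\le C\lambda^n\|\varphi\|_\Omega$ uniformly in $s$.

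By Lemmas \ref{transfer} and \ref{hor}(a),
\[ |\Lambda_\varphi(v)|\le C\lambda^n\|\varphi\|_\Omega\,|DR^nv|_\perp . \]
Take the supremum over $\varphi$ and apply Lemma \ref{hor}(b).
\end{proof}

\subsection{Angles}
Let $[\dot c]$ be the infimum of $\|\db\alpha\|_\infty$ over the qc fields on $\C$, of growth $o(z^2)$, such that $\alpha(c_k)=\dot c_k$ for $0\le k\le2p$. This is the speed of the configuration $(c_0,\dots,c_{2p})$ in the Teichm\"uller metric.

\begin{prop}\label{angle}
For the models of good levels,
\[ [\dot c]+|w|_{V_2}\le C\big(|w|_\perp+\|v\|\big)\ \text{ in case \emph{(A)}},\qquad[\dot c]+|w|_{V_2}\le C|w|_\perp\ \text{ in case \emph{(B)}}. \]
Here $|w|_\perp$ is computed in $T_g$.
\end{prop}

\begin{proof}
In case (B) read $\|v\|$ as $0$, and in case (A) read $\eps$ as $0$. Put $E=|w|_\perp+\|v\|+\eps|w|_{V_2}$. By Proposition \ref{green} and Lemmas \ref{transfer} and \ref{hor}(a), $|\langle\varphi\rangle|\le CE\|\varphi\|_\C$ for all the rational $\varphi$ above.

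For a qc field we have $\int\varphi\,\db\alpha=-\pi\sum\alpha\Res\varphi$. So the Hahn--Banach theorem provides $\alpha$ with $\|\db\alpha\|_\infty\le CE$, $\alpha(c_k)=\dot c_k$ for $k<2p$, and $\alpha(x)=\dot c_{2p}$. Since $\alpha(0)=\alpha(-1)=0$, we have $|\alpha|\le CE$ on $V_0$. Adding a bump supported near $x$, we arrange that $\alpha(c_{2p})=\dot c_{2p}$. Thus $[\dot c]\le CE$.

It remains to show that $|w|_{V_2}\le C([\dot c]+\|v\|)$, for then the term with $\eps$ can be absorbed. Let $\alpha_0$ be a field that nearly realizes $[\dot c]$.

In case (B), define $\alpha_{j+1}=(\alpha_j\circ f-\dot f)/f'$ for $j<p$. Inductively, $\alpha_j(c_k)=\dot c_k$ for $k\le2p-j$. In particular $\alpha_j(c_1)=\dot f(0)$, so $\alpha_{j+1}$ is qc across $0$ and has the same $\db$-norm as $\alpha_j$. On $U$ we have
\[ w=\alpha_0\circ G-G'\alpha_p . \]
Both fields vanish at $0$ and $-1$, so they are $O([\dot c])$ on $V_0$. This bounds $w$.

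In case (A), work first in the normalization of $f:\Omega'\to\Omega$, in which $\alpha_0$ vanishes at $c_0=0$ and $c_1=-1$. Cut $\alpha_0$ off away from $K(f)$, so that it equals $-v/f'$ near $\partial\Omega'$, and $0$ near $\partial\Omega$ and beyond. Its $\db$-norm is now at most $C([\dot c]+\|v\|)$. Define $\alpha_{j+1}$ by the same formula on $\Omega'$, and as $\alpha_0$ outside. Rescaling the deformation subtracts one linear field from all the $\alpha_j$, and we conclude as before.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trans}]
On good levels, \eqref{exp} has been proved, and \eqref{cone} follows from Proposition \ref{angle}. Suppose $n$ is not good. Then $n-1$ is good and $p_n=2p_{n-1}$. Lemma \ref{doubling} gives $|DR^{n-1}v|_\perp\le C|DR^nv|_\perp$, so \eqref{exp} holds. If $r$ is small, then $W_{R^nf}$ and its image under $R^{n-1}f$ lie in the domain $V_2$ of level $n-1$. Hence
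\[ \|DR^nv\|\le C|DR^{n-1}v|_{V_2}\le C\big(|DR^{n-1}v|_\perp+\|v\|\big), \]
and \eqref{cone} follows.
\end{proof}

\subsection{Proof of the Main Theorem}
Let $v\in E^s_f$ be a unit vector, and let $\alpha$ be its field from Lemma \ref{hor}(b). The Beltrami differentials $t\,\db\alpha$ define a holomorphic disk $f_t$ in the hybrid leaf, tangent to $v$. For $t$ in a disk of definite radius and $n\ge n_0$, the maps $R^nf_t$ are holomorphic and uniformly bounded on a definite neighborhood of $\overline W_{R^nf}$. By (F3) and the three circles theorem, $R^nf_t-R^nf$ is exponentially small on $W_{R^nf}$. Cauchy's estimate in $t$ gives $\|DR^nv\|\le C\lambda^n$.

For $f\in\cA$ let $\ell_f$ be a functional of norm one with kernel $E^s_f$, so that $|\ell_f(v)|=|v|_\perp$. Choose $e_n\in T_{R^{-n}f}$ with $\ell_{R^{-n}f}(e_n)=1$ and $\|e_n\|\le2$, and put
\[ u_n=DR^ne_n/\ell_f(DR^ne_n). \]
By Theorem \ref{trans}, $\|u_n\|\le C$ for $n\ge n_0$. Let $m\ge n+n_0$. The same bound, applied at $R^{-n}f$, shows that
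\[ u_m-u_n=DR^ny/\ell_f(DR^ne_n) \]
for a horizontal vector $y$ of bounded norm. So $\|u_m-u_n\|\le C\lambda^{2n}$.

Thus the $u_n$ converge to a vector $u_f$ with $\ell_f(u_f)=1$ and $\|u_f\|\le C$. By the same estimate, $u_f$ does not depend on the choice of the $e_n$. Hence the germ $DRu_f$ is proportional to $u_{Rf}$. Put $E^u_f=\C u_f$. The projection $v\mapsto\ell_f(v)u_f$ has norm at most $C$, and \eqref{exp} gives the expansion. \qed

\section{Parameter disks and the measure problem}\label{s5}

Let $d\ge4$, and let $P_{c_*}$ be real and infinitely renormalizable. Consider a good level $n\ge n_0$, with period $p$ and model $g$. Let $f_c$ be $P_c$ rescaled so that $f_c^p(0)=-1$. Let $\ell$ be a real-symmetric functional of norm one on $T_g$ with kernel $E^s_g$.

\begin{thm}\label{disks}
There is $\eta>0$, independent of $c_*$ and $n$, and a real-symmetric univalent map $c:(\D_\eta,0)\to(\C,c_*)$ on the disk of radius $\eta$, such that the maps $G_t=f_{c(t)}^p$ satisfy
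\[ |G_t-g|_{V_0}\le\eps,\qquad\ell(G_t-g)=t . \]
\end{thm}

\begin{proof}
Suppose $c$ is joined to $c_*$ by a path along which $c_0,\dots,c_{2p}$ stay distinct, and whose Teichm\"uller length is less than a small constant $\kappa$. The motion of these points is realized, in its isotopy class, by an $e^{2\kappa}$-qc map $\Theta_0$. Lifting the isotopy gives $e^{2\kappa}$-qc maps $\Theta_1,\dots,\Theta_p$ with
\[ f_c\circ\Theta_{j+1}=\Theta_j\circ f_{c_*}. \]
The map $\Theta_j$ respects the points $c_k$ with $k\le2p-j$. So all these maps fix $0$ and $-1$, and they are close to the identity in the spherical metric. Now $f_c^k=\Theta_0\circ f_{c_*}^k\circ\Theta_k^{-1}$ for $k\le p$. By Lemma \ref{unbr}, if $\kappa$ is small then $f_c$ has an $\eps$-approximate return modeled on $g$, with definite room in each condition.

Put $\tau(c)=\ell(f_c^p-g)$. Wherever $f_c$ has such a return, Proposition \ref{angle} gives
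\[ [\dot c]\le C|\tau'(c)| . \]
The left side is positive, since $c_2/c_1=1+c^{d-1}$ and $c\ne0$. So $\tau$ has a local inverse $c(t)$ with $c(0)=c_*$.

Let $\eta=\kappa/2C$. Consider the largest disk $\D_{\eta'}\subset\D_\eta$ to which $c(t)$ extends in such a way that the returns persist. The images of its radii have Teichm\"uller length at most $\kappa/2$. So $c(t)$ stays in a compact set of parameters, on a neighborhood of which the returns persist and $\tau'\ne0$. Hence $c(t)$ extends beyond $\overline\D_{\eta'}$, and $\eta'=\eta$. It is univalent because $\tau(c(t))=t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{zero}]
Take good levels $n_j\to\infty$, with data $g_j,\ell_j,c^j(t),G^j_t$. Passing to a subsequence, we may assume that the models converge, and that $G^j_t\to G_t$ locally uniformly on $\D_\eta\times V_0$. Then
\begin{equation}\label{speed}
\ell_j(G_t-G_0)\to t,\qquad|G_t-G_0|_{V_0}=O(t).
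\end{equation}

\emph{Claim.} Let $\hat g$ be a normalized map in the hybrid leaf of $G_0$ such that $\omega=|\hat g-G_0|_{V_0}$ is small. Then $\limsup|\ell_j(\hat g-G_0)|\le C\omega^2$.

Indeed, let $\hat g_j$ be the map in the leaf of $g_j$ with the same external map as $\hat g$. By (F2), $\hat g_j\to\hat g$. The conformal conjugacies outside the filled Julia sets tend to the identity, so the convergence is uniform near $\overline V_1$. Hence, for large $j$, the fundamental annuli of $g_j$ and $\hat g_j$ are related by an equivariant diffeomorphism that is $O(\omega)$-close to the identity in $C^1$. By (F2), it extends to a hybrid conjugacy with Beltrami differential $\mu=O(\omega)$.

The differentials $z\mu$, $|z|<1/C\omega$, give a holomorphic disk of maps $g_{j,z}$, bounded on $V_2$, with $g_{j,0}=g_j$ and $g_{j,1}=\hat g_j$. Its tangent vector at $0$ is horizontal. So the bounded function $z\mapsto\ell_j(g_{j,z}-g_j)$ has a double zero at $0$. The Schwarz lemma proves the claim.

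\smallskip
By the claim and \eqref{speed}, $G_t$ is not in the leaf of $G_0$ for small $t\ne0$.

Next we show that $K(G_t)$ is connected for real $t$ on at least one side of $0$. Put $m(t)=\beta(G_t)-x(G_t)$; the Julia set is connected when $m(t)\ge0$. It suffices to exclude $m(0)=m'(0)=0$. In that case $G_0$ is Ulam--Neumann. Adding to $G_t$ a real multiple of $z^d(z-\beta)$ of size $O(t^2)$ makes it Ulam--Neumann as well. The claim and \eqref{speed} then give $t=O(t^2)$, which is false.

So $\chi(G_t)$ is a real, continuous, non-constant function on an interval inside $(-\eta/2,\eta/2)$. By (F4), $G_t$ has an attracting cycle for all $t$ in some closed subinterval $A$ of positive length. For large $j$ the same is true of $G^j_t$. Thus $c^j(A)$ consists of regular parameters.

By Koebe's theorem, $c^j(A)$ has length at least $C^{-1}|(c^j)'(0)|$, and it lies within $C|(c^j)'(0)|$ of $c_*$. Let $v$ be the tangent vector to the normalized family $P_c$ at $c_*$. Then $|(c^j)'(0)|=1/|DR^{n_j}v|_\perp$. In particular $v$ is not horizontal, so these numbers tend to $0$ by \eqref{exp}. This gives the required intervals. The Lebesgue density theorem completes the proof.
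\end{proof}

\appendix
\section{Unbranched bounds and period doubling}\label{app}

A period doubling followed by an almost Ulam--Neumann map produces two pieces of the postcritical set that nearly touch. We show that this is the only obstruction to \eqref{sep}, and then treat such levels directly.

\begin{proof}[Proof of Lemma \ref{unbr}]
By (F1), the rescaled iterate $g=f^p:U\to V$, $p=p_n$, can be taken from a compact family. Let $\psi_k:V\to f^k(U)$ be the central branches, and let $J=K(g)\cap\R$. The intervals $J_k=\psi_k(J)$ have disjoint interiors. The interval $X_k=f^k(X)=\psi_k(X)$ satisfies $f^p(X_k)=X_k$.

Suppose that $X_k$, $0<k<p$, comes within a small distance $\omega$ of $J$. The map $g$ sends both endpoints of $J$ to $\beta$, and $0\notin X_k$. So $X_k$ lies on the side of $\beta$. It contains the critical point $\psi_k(0)$ of $f^p$. Hence it is not contained in $U$, and it has definite length.

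The endpoint of $J_k$ that lies near $\beta$ is mapped by $f^p$ to the fixed point $\psi_k(\beta)$, which is therefore near $\beta$ too. Since $\beta$ is uniformly repelling, $\psi_k(\beta)=\beta$. So $J_k$ touches $J$, which happens only when $p_n=2p_{n-1}$. Moreover $\psi_k$ has bounded distortion on $J$, so $\beta-x=O(\omega)$. On a $\kappa$-good level, $\omega$ is therefore bounded below.

Replacing $V$ by $g^{-m}(V)$ with bounded $m$, we get $X_k\cap V=\emptyset$ for $0<k<p$. Let $z\in X^{2\rho}$. Then $g(z)$ lies within $O(\rho)$ of a point $y\in X$. Since $0\notin\psi_k(V)$, Koebe's theorem gives
\[ f^k(z)=\psi_k(g(z))=(1+O(\rho))\,\psi_k(y). \]
As $\psi_k(y)\notin V$, the point $f^k(z)$ lies outside $g^{-1}(V)$ when $\rho$ is small. Take $V_{-1}=g^{-1}(V)$.
\end{proof}

\begin{lem}\label{doubling}
Let $f\in\cF$ be renormalizable with period two. If $v\in T_f$ and $DRv\in T_{Rf}$, then $|v|_\perp\le C|DRv|_\perp$.
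\end{lem}

\begin{proof}
Otherwise there are $f_j\to f$ and $v_j$ with $|v_j|_\perp=1$ and $|DRv_j|_\perp\to0$.

Suppose first that $Rf$ is not Ulam--Neumann. Then level $1$ of $f_j$ is $\kappa$-good for a fixed $\kappa$. Lemma \ref{unbr} provides exact returns of the small models. Proposition \ref{green} and Lemmas \ref{transfer} and \ref{hor} give $|v_j|_\perp\le C|DRv_j|_\perp$, a contradiction.

So $g=Rf$ is Ulam--Neumann, and $c_3$ is a repelling fixed point of $f$. By Lemma \ref{hor}, the vectors $v_j^\perp=\zeta_j\circ f_j-f_j'\zeta_j$ have norms between $1$ and $C$, and the $\zeta_j$ are locally bounded outside $V_0$. This equation propagates the bound to compact subsets of $\C\sm K(f)$. Along a subsequence we obtain a limit $v=\zeta\circ f-f'\zeta$ with $\zeta_-\ne0$. By \eqref{stokes}, $v$ is not horizontal.

On a fixed neighborhood of $K(g)$, the vectors $DRv_j^\perp$ converge to $DRv$. There they differ by $o(1)$ from horizontal vectors. By Lemma \ref{hor}(b), used with a smaller $r$, the fields of these horizontal vectors are equicontinuous. So $DRv=\alpha\circ g-g'\alpha$ on $K(g)$, where $\alpha$ is continuous and $\alpha(0)=\alpha(-1)=0$. Thus the velocity of $g^k(0)$ is $\alpha(g^k(0))$. Since $g^2(0)=g^3(0)$, the critical orbit of $f$ satisfies $\dot c_4=\dot c_6$.

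For $k\ge3$, the difference between $\dot c_k$ and the velocity of the fixed point is multiplied by $f'(c_3)$ at each step. As $|f'(c_3)|>1$, this difference must vanish. So $v$ is horizontal by Lemma \ref{hor}(c), a contradiction.
\end{proof}

\begin{thebibliography}{McM2}
\bibitem[AL]{AL} A. Avila, M. Lyubich. The full renormalization horseshoe for unimodal maps of higher degree: exponential contraction along hybrid classes. Publ. Math. IH\'ES 114 (2011). Numbering as in arXiv:1005.4828.
\bibitem[ALM]{ALM} A. Avila, M. Lyubich, W. de Melo. Regular or stochastic dynamics in real analytic families of unimodal maps. Invent. Math. 154 (2003).
\bibitem[ALS]{ALS} A. Avila, M. Lyubich, W. Shen. Parapuzzle of the Multibrot set and typical dynamics of unimodal maps. J. Eur. Math. Soc. 13 (2011).
\bibitem[Cl]{Cl} T. Clark. Regular or stochastic dynamics in families of higher-degree unimodal maps. Ergodic Theory Dynam. Systems 34 (2014).
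\bibitem[CST]{CST} T. Clark, S. van Strien, S. Trejo. Complex bounds for real maps. Comm. Math. Phys. 355 (2017).
\bibitem[DH]{DH} A. Douady, J. H. Hubbard. A proof of Thurston's topological characterization of rational functions. Acta Math. 171 (1993).
\bibitem[Ep]{Ep} A. Epstein. Infinitesimal Thurston rigidity and the Fatou--Shishikura inequality. Stony Brook IMS preprint, 1999.
\bibitem[FS]{FS} C. Fefferman, E. Stein. $H^p$ spaces of several variables. Acta Math. 129 (1972).
\bibitem[KSS]{KSS} O. Kozlovski, W. Shen, S. van Strien. Rigidity for real polynomials. Ann. of Math. 165 (2007).
\bibitem[Le]{Le} G. Levin. On an analytic approach to the Fatou conjecture. Fund. Math. 171 (2002).
\bibitem[LvS]{LvS} G. Levin, S. van Strien. Local connectivity of the Julia set of real polynomials. Ann. of Math. 147 (1998).
\bibitem[LSW]{LSW} M. Lin, W. Shen, Y. Wang. Complex analytic structure of hybrid classes of generalized polynomial-like mappings. arXiv:2610.25983.
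\bibitem[L1]{L1} M. Lyubich. Feigenbaum--Coullet--Tresser universality and Milnor's hairiness conjecture. Ann. of Math. 149 (1999).
\bibitem[L2]{L2} M. Lyubich. Almost every real quadratic map is either regular or stochastic. Ann. of Math. 156 (2002).
\bibitem[LY]{LY} M. Lyubich, M. Yampolsky. Dynamics of quadratic polynomials: complex bounds for real maps. Ann. Inst. Fourier 47 (1997).
\bibitem[Ma]{Ma} P. Makienko. Remarks on the Ruelle operator and the invariant line fields problem, II. Ergodic Theory Dynam. Systems 25 (2005).
\bibitem[McM1]{McM1} C. McMullen. Amenability, Poincar\'e series and quasiconformal maps. Invent. Math. 97 (1989).
\bibitem[McM2]{McM2} C. McMullen. Renormalization and 3-manifolds which fiber over the circle. Princeton University Press, 1996.
\bibitem[Sm]{Sm} D. Smania. Solenoidal attractors with bounded combinatorics are shy. Ann. of Math. 191 (2020).
\bibitem[Su]{Su} D. Sullivan. Bounds, quadratic differentials, and renormalization conjectures. AMS Centennial Publications II, 1992.
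\bibitem[Ts]{Ts} M. Tsujii. A simple proof for monotonicity of entropy in the quadratic family. Ergodic Theory Dynam. Systems 20 (2000).
\bibitem[W]{W} Y. Wang. The full renormalization horseshoe for multimodal maps. arXiv:2102.12268.
\end{thebibliography}

\end{document}
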